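# A uniform rate for the disjointness of Möbius from horocycle flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the correlation of the Möbius function with a discrete horocycle orbit of length $N$ is $O(N/\log N)$, for every lattice in $SL_2(\mathbb R)$, with or without cusps, and uniformly in the initial point. We deduce this from an inequality of Montgomery–Vaughan type for bounded multiplicative functions. The dynamical part of the proof applies to unipotent flows on quotients of any simple linear Lie group.

## 1. Introduction

Sarnak [Sa] conjectured that the Möbius function $\mu$ does not correlate with any sequence produced by a dynamical system of zero entropy. Bourgain, Sarnak and Ziegler [B-S-Z] proved this for horocycle flows, and Peckner [P] extended it to unipotent translations. Both proofs use Ratner's rigidity theorems and give $o(N)$ for each initial point separately. Here we prove a rate which holds for every lattice in $SL_2(\mathbb R)$ and is uniform in the initial point.

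Let $G=SL_2(\mathbb R)$, let $\Gamma$ be a lattice in $G$, and let $u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}$. Give $X=\Gamma\backslash G$ its invariant probability measure and the metric induced by a left invariant Riemannian metric on $G$. For $f:X\to\mathbb C$ put $\|f\|=\sup|f|+\operatorname{Lip}(f)$.

**Theorem 1.** *Let $\Gamma$ be any lattice in $SL_2(\mathbb R)$. For all $x\in X$ and $N\ge2$,*
$$\sum_{n\le N}\mu(n)f(xu_n)\ll \|f\|\,\frac N{\log N},\tag{1.1}$$
*with an implied constant depending only on $X$.*

**Note 1.** By approximation, the $o(N)$ of [B-S-Z] is uniform in $x$ for every $f$ continuous on the one point compactification of $X$. Uniformity for horocycle flows is among the questions raised in [K-L-U]. The closest quantitative work is that of Forni, Kanigowski and Radziwiłł [F-K-R] on products of two primes, for cocompact arithmetic lattices and for $SL_2(\mathbb Z)$. They estimate bilinear sums using the effective equidistribution theorem of [L-M-W]. Where their bilinear estimates hold, they record the bound $N(\log\log N)^{-4}$ for multiplicative functions.

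When $X$ has cusps, an orbit may follow a closed horocycle of any length, and it may then correlate with a Dirichlet character. To measure this, choose $\sigma_1,\sigma_2,\dots\in G$ so that the points $\sigma_i\infty$ represent the cusps and $\sigma_iu_1\sigma_i^{-1}\in\Gamma$. Put
$$R(x,N)=\min\big(N,\ \min\,(v^2N^2+w^2)\big),\tag{1.2}$$
where $(v,w)$ runs over the bottom rows of all $g$ such that $x=\Gamma\sigma_ig$ for some $i$. If $X$ is compact, $R(x,N)=N$.

**Theorem 2.** *There is $c=c(\Gamma)>0$ such that for every multiplicative $\nu$ with $|\nu|\le1$, every $f$ with $\int f=0$, and all $x\in X$ and $N\geq 2$,*
$$\sum_{n\le N}\nu(n)f(xu_n)\ll\|f\|\Big(\frac N{\log N}+\frac N{R(x,N)^c}\Big).\tag{1.3}$$

**Note 2.** This has the shape of the bound of Montgomery and Vaughan [M-V] for $\sum\nu(n)e^{2\pi i\alpha n}$. A term depending on $R$ is needed, as one sees by taking $\nu=1$ on a closed horocycle.

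The first term is best possible for every $x$. Take $f=e^{i\psi}-\int e^{i\psi}$ with $\psi$ real, Lipschitz and nonconstant, so that $|f|\gg1$. Let $\nu(p)=\overline{f(xu_p)}/|f(xu_p)|$ for primes $N/2<p\le N$, and let $\nu$ vanish at all other prime powers. The sum is then $\gg N/\log N$ for large $N$.

Much of the argument is not special to $SL_2(\mathbb R)$. Let $G\subset SL_d(\mathbb R)$ be a connected Lie group with simple Lie algebra, $\Gamma$ a lattice, and $u_t=\exp(tU)$ a nontrivial unipotent subgroup. For $2\le R\le N$, call $x\in X=\Gamma\backslash G$ *$(N,R)$-equidistributed* if
$$\Big|\int_I\psi(xu_t)\,dt-|I|\int_X\psi\Big|\le\|\psi\|\frac NR\tag{1.4}$$
for all $\psi$ and all intervals $I\subset[0,N]$.

**Theorem 3.** *In this setting let $x$ be $(N,R)$-equidistributed, let $\int f=0$, and let $\nu$ be multiplicative with $|\nu|\le1$. Then*
$$\sum_{n\le N}\nu(n)f(xu_n)\ll\|f\|\frac N{\log R},\tag{1.5}$$
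*with an implied constant depending only on $X$ and $U$.*

**Note 3.** The hypothesis concerns one continuous orbit in $X$, and nothing is assumed about $X\times X$. By [R2] one may take $R\to\infty$ with $N$ whenever the orbit is dense. By [L-M-W, Theorem 1.2] one may take $R=N^c$, for every $x$ and large $N$, when $\Gamma$ is a cocompact arithmetic lattice in $SL_2(\mathbb C)$ with no periodic $SL_2(\mathbb R)$-orbit.

In Section 2 we add a sieve to the bilinear criterion of [Ka] and [B-S-Z]. Section 3 contains our substitute for the classification of joinings: the orbit segments which correlate with one given function fall into few clusters. In Section 4 we deduce bilinear estimates and Theorem 3. In Section 5 we treat orbits near closed horocycles and prove Theorems 1 and 2.

Throughout, $c$ and $C$ denote small and large positive constants, depending only on $X$ and $U$, which may change from line to line. We write $e(t)=e^{2\pi it}$, use $\mathbb E$ for an average, and normalize $\|f\|\le1$.

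## Section 2. A sifted bilinear inequality

For a set $\mathcal P$ of primes put $V(\mathcal P)=\prod_{p\in\mathcal P}(1-1/p)$. Call an integer *sifted* by $\mathcal P$ if it has no prime factor in $\mathcal P$. We use Selberg's weights in the enveloping form of [R-R] and [G-T].

**Lemma 1.** *Let $z\ge2$ and let $\mathcal P$ be a set of primes at most $z$. There is $W:\mathbb Z\to[0,\infty)$ such that $W(k)\gg1/V(\mathcal P)$ for sifted $k$, and*
$$W(k)=1+\sum_\theta\omega_\theta e(\theta k),\qquad\omega_\theta\ll q^{-1/2}.\tag{2.1}$$
*Here $\theta$ runs over the reduced fractions in $(0,1)$ whose denominator $q\le z^2$ is a squarefree product of primes in $\mathcal P$.*

**Proof.** Let $\mathcal Q$ be the set of squarefree $q\le z$ composed of primes in $\mathcal P$, and let $c_q$ be the Ramanujan sum. Put
$$S=\sum_{q\in\mathcal Q}\frac1{\varphi(q)},\qquad W(k)=\frac1S\Big(\sum_{q\in\mathcal Q}\frac{\mu(q)c_q(k)}{\varphi(q)}\Big)^2.$$
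By orthogonality $W$ has mean $1$, and $W(k)=S$ for sifted $k$. Also
$$S\prod_{p\le z,\ p\notin\mathcal P}(1-1/p)^{-1}\ge\sum_{q\le z}\frac{\mu^2(q)}{\varphi(q)}\ge\log z,$$
so $S\gg1/V(\mathcal P)$ by Mertens' theorem.

Since $W$ is invariant under multiplication by units modulo its period, $\omega_{a/q}$ is the mean of $Wc_q/\varphi(q)$. Write the members of $\mathcal Q$ as $q_1q_2$ with $q_1\mid q$ and $(q_2,q)=1$. We have $|c_{q_1}|\le\varphi(q_1)$, and the $c_{q_2}$ remain orthogonal on each class modulo $q$. Hence $W$ has mean at most $\tau(q)^2$ on each class, $\tau$ being the divisor function. The mean of $|c_q|$ is $\tau(q)\varphi(q)/q$, so $|\omega_{a/q}|\le\tau(q)^3/q$. ∎

We call $z$ the level of $W$. There are at most $z^4$ frequencies $\theta$. They are $z^{-4}$-separated and at distance at least $z^{-2}$ from $\mathbb Z$. Hence $W$ has sum $|I|+O(z^6)$ on any interval $I$, and $I$ contains $O(V(\mathcal P)|I|+z^6)$ sifted integers. If all primes in $\mathcal P$ exceed $z_0$, then for every real $\alpha$
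$$\sum_{k\in I}(W(k)-1)e(\alpha k)\ll|I|z_0^{-1/2}+z^8.\tag{2.2}$$

For $j\ge2$ let $B_j$ be the set of integers in $(j^2,(j+1)^2]$, let $P_j$ be the set of primes in $B_j$, and let $K_j=N/(j+1)^2$. By Brun–Titchmarsh, $|P_j|\ll j/\log j$.

Fix a set $\mathcal J$ of integers in $[2,N^{1/100}]$. Let $\mathcal P$ be the union of the $P_i$ with $i\in\mathcal J$, and let $\mathcal P_{>j}$ be the union of those with $i>j$. Put $V=V(\mathcal P)$ and $V_j=V(\mathcal P_{>j})$, so that
$$V_j\ll V\log j.\tag{2.3}$$
Let $Q_j$ be the set of $k\le K_j$ sifted by $\mathcal P_{>j}$.

**Lemma 2.** *Let $|F|\le1$ and let $\nu$ be multiplicative with $|\nu|\le1$. Suppose that for $j\in\mathcal J$*
$$\sum_{k\in Q_j}\Big|\sum_{p\in P_j}\nu(p)F(pk)\Big|^2\le\varepsilon_j^2\,V_jK_j\Big(\frac j{\log j}\Big)^2.\tag{2.4}$$
*Then*
$$\sum_{n\le N}\nu(n)F(n)\ll NV+N\sum_{j\in\mathcal J}\frac{\varepsilon_jV_j}{j\log j}.\tag{2.5}$$

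**Proof.** There are $O(NV)$ integers $n\le N$ sifted by $\mathcal P$. Assign any other $n$ to the largest $j\in\mathcal J$ for which $n=pk$ with $p\in P_j$. Then $k$ is sifted by $\mathcal P_{>j}$.

By the sieve bound above, the number of pairs $(p,k)$ with $K_j<k\le N/j^2$ is $O(j\cdot V_jN/j^3)$. The number in which $k$ has a prime factor in $P_j$ is $O(j^2\cdot V_jN/j^4)$. For the remaining pairs, $n$ determines $(p,k)$ and $\nu(n)=\nu(p)\nu(k)$. So the integers assigned to $j$ contribute
$$\sum_{k\in Q_j}\nu(k)\sum_{p\in P_j}\nu(p)F(pk)+O(NV_j/j^2).$$
Apply Cauchy's inequality, using $|Q_j|\ll V_jK_j$, and sum the errors by (2.3). ∎

## Section 3. Orbits with a common correlation

In this section and the next, $G$, $\Gamma$ and $u_t$ are as in Theorem 3. By Jacobson–Morozov, $U$ lies in an $\mathfrak{sl}_2$-triple. Its diagonal subgroup $a_\lambda$, $\lambda>0$, satisfies $a_\lambda u_ta_\lambda^{-1}=u_{\lambda t}$.

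Write $|g|$ for the operator norm and $\langle g\rangle=\max(|g|,|g^{-1}|)\le|g|^d$. Right translation by $g$ has Lipschitz constant $O(\langle g\rangle^2)$ on $X$. We need four standard facts.

First, the action is polynomially mixing:
$$\int_X\psi_1(y)\psi_2(yg)\,dy=\int\psi_1\int\psi_2+O(\|\psi_1\|\|\psi_2\|\,|g|^{-c}).\tag{3.1}$$
This comes from the spectral gap; see [Be] and [K-M, §3]. The Lipschitz form follows from the smooth one by convolution.

Second, the complement of $X(T)=\{\Gamma g:|g|\le T\}$ has measure $O(T^{-c})$ [K-M, §5]. Put $\chi_T(y)=\min(1,\operatorname{dist}(y,X(T)))$. Then
$$\|\chi_T\|\le2,\qquad\int\chi_T\ll T^{-c},\qquad \chi_T(y)<1\ \Rightarrow\ y\in X(CT).\tag{3.2}$$

Third, there is a neighborhood $\Omega$ of $1$ in $G$ such that
$$\text{if }\gamma\in\Gamma\text{ is conjugate into }\Omega,\text{ all eigenvalues of }\operatorname{Ad}\gamma\text{ have modulus }1.\tag{3.3}$$
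For compact $X$ such a $\gamma$ is trivial. In rank one, the positive translation lengths in $\Gamma$ are bounded below. In the remaining case $\operatorname{Ad}\Gamma$ preserves a lattice in the Lie algebra, by arithmeticity [Ma], so the characteristic polynomial of $\operatorname{Ad}\gamma$ is integral and must be a power of $t-1$.

Fourth, a nonzero matrix polynomial $\Pi$ of degree at most $2d$ satisfies Remez's inequality
$$\big|\{h\in I:|\Pi(h)|\le\eta\max_I|\Pi|\}\big|\ll\eta^{1/(2d)}|I|.\tag{3.4}$$
Moreover $|\Pi'|\ll\max_I|\Pi|/|I|$ on $I$, and enlarging $I$ by a factor $M$ multiplies the maximum by $O(M^{2d})$. We apply these facts to
$$g(h)=u_{-h}\,g\,u_h.$$

The next lemma combines polynomial divergence, as used in [R1], with the Halász–Montgomery method for large values.

**Lemma 3.** *Given $0<\epsilon<1$ there is $0<\epsilon'<\epsilon/10$ such that the following holds for large $H$ and $\delta=H^{-\epsilon'}$. Let $\int f=0$. There is $\Delta:X\to[0,3]$ with $\|\Delta\|\le H^\epsilon$ and $\int\Delta\le\delta^7$, having the following property.*

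*Let $b$ be measurable with $|b|\le1$, and let $(y_i,\xi_i)$ be a finite family in $X\times[-1,1]$ such that*
$$\mathbb E_{h\in[0,H]}\Delta(y_iu_h)\le\delta^5,\qquad\big|\mathbb E_{h\in[0,H]}\,b(h)f(y_iu_h)e(\xi_ih)\big|\ge\delta.\tag{3.5}$$
*Then there is a subfamily of proportion at least $H^{-\epsilon}$ in which any two members satisfy*
$$|\xi_i-\xi_{i'}|\le H^{\epsilon-1},\qquad y_{i'}=y_ig\ \text{ with }\ |g(h)-1|\le\delta\ \text{ on }[0,H].\tag{3.6}$$

**Proof.** Let $r$ be a large integer and put $\epsilon'=r^{-2}$, $M=\lfloor H^{1/r}\rfloor$ and $Q=M^{2d+4}$. Then $\delta^{-r}\le2M$. The exponents $c,C$ below do not depend on $r$. Taking $r$ and then $H$ large, we may therefore assume $M^{-c}\le\delta^8$ and $M^C\le H^\epsilon$.

*The function $\Delta$.* Put $A(g)=\int f(y)\overline{f(yg)}\,dy$ and $L=M^{C_1}$, and define
$$\Delta(y)=\chi_M(y)+\sup_{\langle g\rangle\le Q}\Big|\mathbb E_{s\in[0,L]}f(yu_s)\overline{f(yu_sg)}-A(g)\Big|.$$
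By (3.1), each expression under the supremum has $L^2$ norm $O(Q^CL^{-c})$. Up to $O(1/M)$, the supremum may be restricted to $Q^C$ elements $g$. Fix the integer $C_1$ so large that $\int\Delta\ll M^{-c}$. We also have $\|\Delta\|\le M^C$.

*Orthogonality at intermediate distance.* Let $F_i(h)=f(y_iu_h)e(\xi_ih)$. For an interval $I$ put
$$D_I(i,i')=(1+|I||\xi_i-\xi_{i'}|)\min_{g:\ y_{i'}=y_ig}\ \max_{h\in I}\langle g(h)\rangle.$$
This is symmetric, and $D_I(i,i'')\le D_I(i,i')D_I(i',i'')$. Let $C_2=C_1+4d+9$. We claim that if $|I|\ge M^{C_2}$ and $M<D_I(i,i')\le Q$, then
$$|\mathbb E_IF_i\overline{F_{i'}}|\le\mathbb E_{h\in I}\Delta(y_iu_h)+O(M^{-c}).\tag{3.7}$$

Take the minimizing $g$, so that $y_{i'}u_h=y_iu_hg(h)$, and let $\xi=\xi_i-\xi_{i'}$. During a time $L$, both $g(h)$ and $e(\xi h)$ move a distance $O(Q^2L/|I|)=O(1/M)$. Replace $h$ by $h+s$ and average over $s\in[0,L]$. This reduces (3.7) to
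$$\mathbb E_{h\in I}A(g(h))e(\xi h)\ll M^{-c}.$$
If $\max_I\langle g(h)\rangle\ge M^{1/4}$, this follows from (3.1) and (3.4). Otherwise $|\xi||I|\gg M^{3/4}$, while $A(g(h))$ has Lipschitz constant $O(M^{1/2}/|I|)$, and we integrate by parts.

*Selection of intervals.* Divide $[0,H]$ into $M$ equal parts, and repeat until there are $r-C_2$ generations. The smallest intervals have length between $M^{C_2}$ and $2M^{C_2}$. For a suitable $|\omega_i|=1$, the function
$$\zeta_i(h)=\operatorname{Re}(\omega_ib(h)F_i(h))-\delta^{-3}\Delta(y_iu_h)$$
is at most $1$ and has mean at least $\delta/2$ on $[0,H]$. Remove the maximal intervals of the subdivision on which its mean is less than $\delta/4$. What remains has measure at least $\delta H/4$.

Hence there is a chain $I_0\subset I_1\subset\dots\subset[0,H]$, one interval from each generation, such that a proportion at least $\delta/4$ of the family satisfies
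$$|\mathbb E_{I_k}bF_i|\ge\delta/4,\qquad\mathbb E_{h\in I_k}\Delta(y_iu_h)\le\delta^3\qquad\text{for all }k.\tag{3.8}$$
Keep only these members.

*Clustering.* Let $h_0$ be the left end of $I_0$. By (3.8) and (3.2), the points $y_iu_{h_0}$ lie in $X(M^C)$. Divide their representatives into boxes whose side is a sufficiently high power of $1/M$, and divide $[-1,1]$ into intervals of length at most $1/|I_0|$. We find a proportion $M^{-C}$ of the members with $D_{I_0}\le M^2$ pairwise.

Suppose that a subfamily has $D_{I_{k-1}}\le M^2$ pairwise. By polynomial growth it has $D_{I_k}\le Q$ pairwise. Choose in it a maximal set with $D_{I_k}>M$ pairwise, say of size $n$. By (3.7), (3.8) and Cauchy's inequality,
$$(n\delta/4)^2\le n+2\delta^3n^2,$$
so $n\le32\delta^{-2}$. Every member has $D_{I_k}\le M$ with one of these $n$. Thus a proportion $\delta^2/32$ of the subfamily has $D_{I_k}\le M^2$ pairwise.

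Going up the chain costs a factor at most $(32\delta^{-2})^r\le M^3$. We are left with a proportion $M^{-C}$ of the original family on which $D_{[0,H]}\le M^2$. This gives the first part of (3.6).

Fix one of these members $i_0$ and write $y_i=y_{i_0}g_i$, with $\langle g_i(h)\rangle\le M^2$ on $[0,H]$. The polynomials $s\mapsto g_i(Hs)$ lie in a ball of radius $M^2$ in a space of bounded dimension. So a further proportion $M^{-C}$ of them agree to within $M^{-3}$ on $[0,1]$. For these, $g=g_i^{-1}g_{i'}$ satisfies $|g(h)-1|\le1/M\le\delta$. ∎

Next we show that two different dilates of one orbit are rarely close in the sense of (3.6). The proof uses the linearization method of [D-M].

**Lemma 4.** *There are $\kappa,\eta_0\in(0,1/2)$ with the following property. Let $x_i=xu_{s_i}a_{\lambda_i}$ for $i=1,2$, where $|s_i|\le N$, $\lambda_i\in[1-\eta_0,1]$ and $|\lambda_1-\lambda_2|\ge N^{-\kappa}$. Let $x_1$ be $(N,R)$-equidistributed and let $2\le H\le R^\kappa$. Let $Z$ be the set of $t\in[0,N-H]$ for which there is $g$ with $x_2=x_1g$ and $|g(h)-1|\le\eta_0$ on $[t,t+H]$. Then $|Z|\ll NH^{-\kappa}$.*

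**Proof.** We may assume $H$ is large. Put $Q=H^{1/8}$. Decompose matrices into weight components $g=\sum g^{(k)}$, where $a_\lambda g^{(k)}a_\lambda^{-1}=\lambda^{k/2}g^{(k)}$.

Suppose $|g(h)|\le Q$ on an interval $J$ with $|J|\ge1$. Differentiation gives $(\operatorname{ad}U)^kg(h)\ll Q|J|^{-k}$. Since $(\operatorname{ad}U)^k$ is injective on the space of weight $-k$, we have $g(h)^{(-k)}\ll Q|J|^{-k}$ for $k>0$. Hence, for $h\in J$ and $1\le\lambda\le|J|^2$,
$$a_\lambda^{-1}g(h)a_\lambda=g(h)^{(0)}+O\big(Q\lambda^{-1/2}+Q\lambda^{1/2}/|J|\big).\tag{3.9}$$
Taking components in $g'(h)=-[U,g(h)]$ also gives
$$[U,g(h)^{(0)}]\ll Q/|J|,\qquad\tfrac d{dh}g(h)^{(0)}\ll Q/|J|^2.\tag{3.10}$$

For $t\in Z$ and a corresponding $g$, let $J$ be the component of $\{h\in[0,N]:|g(h)|\le Q\}$ which contains $[t,t+H]$. We first show that $J\ne[0,N]$.

The relation $x_2=x_1g$ shows that some element of $\Gamma$ is conjugate to $g(t)u_sa_\rho$, where $\rho=\lambda_1/\lambda_2$ and $s\ll N$. If $J=[0,N]$, conjugate further by $a_\lambda$ with $\lambda=N^{3/2}$. By (3.9) we obtain
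$$\gamma'=g(t)^{(0)}a_\rho+O(N^{-1/8}).$$
This lies in $\Omega$ if $\eta_0$ is small. By (3.10), $\operatorname{Ad}(\gamma')U=\rho U+O(N^{-1/8})$. So (3.3) gives
$$|\rho-1|^{\dim G}\le|\det(\operatorname{Ad}\gamma'-\rho)|\ll N^{-1/8},$$
which is false for small $\kappa$.

Therefore $|g(h)|=Q$ at an end of $J$. By (3.4), the part of $J$ where $|g(h)|\le2$ has measure $O(Q^{-1/(2d)}|J|)$. These parts, over all pairs $(g,J)$, cover $Z$. It remains to bound the overlap of the intervals $J$.

Let $E=\{h\in[0,N]:\chi_T(x_1u_ha_H)=1\}$. By (1.4) and (3.2),
$$|E|\ll N(T^{-c}+H^C/R).$$
By (3.9) and (3.10), $a_H^{-1}g(h)a_H$ is bounded for $h\in J$, and it takes $x_1u_ha_H$ to $x_2u_ha_H$. The number of elements of $\Gamma$ in a norm ball grows polynomially. Hence a point $h\notin E$ belongs to $J$ for $O(T^C)$ pairs $(g,J)$.

The pairs with $|J\cap E|\le|J|/2$ thus have $\sum|J|\ll T^CN$. By the covering lemma for intervals, the other $J$ have a union of measure $O(|E|)$. So
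$$|Z|\ll N\big(T^{-c}+H^C/R+T^CQ^{-1/(2d)}\big).$$
Take $T$ to be a small power of $H$, and then take $\kappa$ small. ∎

## Section 4. Bilinear sums along equidistributed orbits

As in [V], we pass from integrals to sums by means of twisted integrals. Note first that if $x$ is $(N,R)$-equidistributed and $H\le R^{1/2}$, then the function $\Delta$ of Lemma 3 satisfies, by (1.4) and Markov's inequality,
$$\big|\{t\in[0,N]:\mathbb E_{h\in[0,H]}\Delta(xu_{t+h})>\delta^6\}\big|\ll\delta N.\tag{4.1}$$

**Lemma 5.** *There is $c_1>0$ with the following property. If $x_1,x_2$ are $(N,R)$-equidistributed, $\|f_1\|,\|f_2\|\le1$, $\int f_2=0$ and $|\xi|\ge R^{-c_1}$, then*
$$\int_0^Nf_1(x_1u_t)f_2(x_2u_t)e(\xi t)\,dt\ll NR^{-c_1}.\tag{4.2}$$

**Proof.** Let $H$ be a small power of $R$, and suppose $|\xi|\ge H^{-1/4}$. Apply Lemma 3 to $f_2$ with $\epsilon=1/10$. Let $Y$ be the set of $y'$ with $\mathbb E_{h\in[0,H]}\Delta(y'u_h)\le\delta^6$, and put
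$$\Theta(y)=\sup_{y'\in Y}\big|\mathbb E_{h\in[0,H]}f_1(yu_h)f_2(y'u_h)e(\xi h)\big|.$$
Then $\|\Theta\|\le H^C$. Shift $t$ by $h\in[0,H]$ and average. By (4.1) and (1.4), the integral in (4.2) is
$$\ll N\int\Theta+N\delta+NH^C/R.$$
So it suffices to prove $\int\Theta\ll\delta$.

For $1\le i\le H^{1/4}$ let $\xi_i=iH^{-3/4}$, and define $\lambda_i=1+O(H^{-1/4})$ by $\xi/\lambda_i=\xi+\xi_i$. Fix $y$ and put $b(h)=f_1(yu_h)e(\xi h)$.

Suppose that $\Theta(ya_{\lambda_i})>2\delta$. Choose $y'\in Y$ which shows this, and let $y_i=y'a_{\lambda_i}^{-1}$. The substitution $h\mapsto h/\lambda_i$ gives
$$\big|\mathbb E_{h\in[0,H]}b(h)f_2(y_iu_h)e(\xi_ih)\big|\ge2\delta-O(H^{-1/4})\ge\delta,$$
$$\mathbb E_{h\in[0,H]}\Delta(y_iu_h)\le2\delta^6+O(H^{1/10-1/4})\le\delta^5.$$
No two of the $\xi_i$ satisfy (3.6), so by Lemma 3 there are at most $H^{1/10}$ such $i$. Hence $\mathbb E_i\Theta(ya_{\lambda_i})\ll\delta$ for every $y$. Integrating over $y$, and using invariance of the measure, gives $\int\Theta\ll\delta$. ∎

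Now let $\int f=0$. For $m\in B_j$ let $|\alpha_m|\le1$ and $0\le s_m\le N$, and suppose that every $xu_{s_m}$ is $(N,R)$-equidistributed. Put
$$S(t)=\mathbb E_{m\in B_j}\,\alpha_mf(xu_{s_m+mt}).$$
The shifts $s_m$ will be needed in Section 5.

Let $\lambda_m=m/(j+1)^2$, $x_m=xu_{s_m}a_{\lambda_m}$ and $f_m(y)=f(ya_{\lambda_m}^{-1})$. The points $x_m$ are $(N,R/C)$-equidistributed for large $R$, and
$$S\big(t/(j+1)^2\big)=\mathbb E_m\,\alpha_mf_m(x_mu_t).\tag{4.3}$$

**Lemma 6.** *If $j\le R^c$, then $\int_0^{K_j}|S(t)|^2dt\ll K_jj^{-c}$.*

**Proof.** We may assume $j$ is large. Replacing $f_m$ by $f$ in (4.3) costs $O(1/j)$. Apply Lemma 3 with $H=j$ and $\epsilon=\kappa/10$. For each $t\le N-H$ choose $|b|\le1$ such that
$$\mathbb E_{h\in[0,H]}\big|\mathbb E_m\alpha_mf(x_mu_{t+h})\big|=\mathbb E_m\alpha_m\,\mathbb E_{h\in[0,H]}b(h)f(x_mu_{t+h}).\tag{4.4}$$
By (4.1), the $m$ for which $(x_mu_t,0)$ fails (3.5) contribute $O(\delta)$ to (4.4), on average over $t$.

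Suppose that at least $\delta|B_j|$ values of $m$ satisfy (3.5). Then Lemma 3 gives $\gg j^{2-4\epsilon}$ pairs $m\ne m'$ for which $t$ lies in the set $Z$ attached to $x_m,x_{m'}$ in Lemma 4. That lemma applies because $|\lambda_m-\lambda_{m'}|\ge(j+1)^{-2}$. So such $t$ have measure $O(Nj^{4\epsilon-\kappa})=O(\delta N)$.

Thus the mean of $|S|$ on $[0,K_j]$ is $O(\delta)$. Since $|S|\le1$, the lemma follows. ∎

**Corollary 7.** *There is $0<\beta<1/100$ such that if $j\le R^\beta$, and $W$ is either $1$ or a weight from Lemma 1 of level $z\le R^{3\beta}$, then*
$$\sum_{k\le K_j}W(k)|S(k)|^2\ll K_jj^{-c}.\tag{4.5}$$

**Proof.** Let $\theta$ be $0$ or a frequency in (2.1). The function $|S(t)|^2e(\theta t)$ has Lipschitz constant $O(j^2)$. Integrating it against the Fejér kernel of order $T=\lceil R^{c_1/2}\rceil$ gives
$$\sum_{k\le K_j}|S(k)|^2e(\theta k)=\sum_{|h|<T}\Big(1-\frac{|h|}T\Big)\int_0^{K_j}|S(t)|^2e((\theta+h)t)\,dt+O(1+K_jj^2T^{-1/2}).$$
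The term $\theta=h=0$ is covered by Lemma 6.

In every other term $|\theta+h|\ge z^{-2}$. Expand the square, rescale by (4.3), and apply Lemma 5 with $\xi=(\theta+h)/(j+1)^2$. Each such integral is $O(K_jR^{-c_1})$. There are $O(z^4)$ values of $\theta$, so for small $\beta$ the total error is $O(K_jR^{-\beta})$. ∎

**Proof of Theorem 3.** We may assume $R$ is large. Apply Lemma 2 with $F(n)=f(xu_n)$ and $\mathcal J=\{j:2\le j\le R^\beta\}$, so that $V\ll1/\log R$. On $[1,K_j]$ we have $1_{Q_j}\ll V_jW$, where $W$ is the weight of level $R^{3\beta}$ for $\mathcal P_{>j}$. Corollary 7, with $s_m=0$ and $\alpha_m=\nu(m)1_{P_j}(m)$, gives (2.4) with $\varepsilon_j\ll j^{-c}$. By (2.3), the right side of (2.5) is $O(NV)$. ∎

## Section 5. Cusps and Möbius disjointness

We return to $G=SL_2(\mathbb R)$, with $a_\lambda=\operatorname{diag}(\lambda^{1/2},\lambda^{-1/2})$. We use the standard estimate
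$$\mathbb E_{t\in[0,T]}\,\psi(yu_t)=\int\psi+O(\|\psi\|Q^CT^{-c})\qquad\text{if }T\geq 1,\ ya_T\in X(Q).\tag{5.1}$$
To obtain it, thicken $ya_Tu_{[0,1]}$ by $\eta$ in the lower triangular group, which translation by $a_T^{-1}$ does not expand. Then apply (3.1) to a bump function of norm $(Q/\eta)^C$ and optimize $\eta$. A sharp form is in [St].

The approximation of an orbit by closed horocycles used below is in the spirit of [St], [S-U] and [F-K-R]. Let $x=\Gamma\sigma g$, where $\sigma$ is one of the $\sigma_i$ and $g$ has bottom row $(v,w)$. Put
$$\ell(t)=vt+w,\qquad R=v^2N^2+w^2.$$
On $[0,N]$ we have $|\ell|\le\sqrt{2R}$, and $|\ell|\ge\eta\sqrt R$ outside an interval of length $O(\eta N)$. If $\phi$ is the fractional linear map of $g$, then
$$gu_t=u_{\phi(t)}\begin{pmatrix}1/\ell(t)&0\\v&\ell(t)\end{pmatrix},\qquad\phi'(t)=\ell(t)^{-2}.\tag{5.2}$$

**Lemma 8.** *If $x$ has such a representation with $R\le N$ and $R$ large, then $x$ is $(N,R^c)$-equidistributed. If $R(x,N)=N$ and $N$ is large, then $x$ is $(N,N^c)$-equidistributed.*

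**Proof.** In the first case let $T=\eta^2R$. Since $\phi(t)$ may be reduced modulo $1$, (5.2) shows that $xu_ta_T\in X(C/\eta)$ whenever $|\ell(t)|\ge\eta\sqrt R$. Average (5.1), with $y=xu_t$, over $t\in I$. The error in (1.4) is then $O(\|\psi\|N(\eta+\eta^{-C}R^{-c}))$. Take $\eta$ to be a small negative power of $R$.

In the second case $xa_N$ lies in a fixed compact set, so $xa_T\in X(CN/T)$ for $T\le N$. Use (5.1) on $[0,T]$ for $T\ge N^{1-c}$, and the trivial bound for smaller $T$. ∎

We now prove Theorem 2. Let $\int f=0$, $F(t)=f(xu_t)$ and $R=R(x,N)$. We may assume $R$ is large.

**Case 1.** *In which $R\ge N^{10^{-6}}$.* Here (1.3) follows from Lemma 8 and Theorem 3.

**Case 2.** *In which $R<N^{10^{-6}}$.* Theorem 3 gives only $N/\log R$, so we must also use primes much larger than $R$.

Take the representation attaining (1.2). Put $z=N^{1/1000}$, $L=\lfloor N^{1/3}\rfloor$ and
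$$\Phi(s,\ell)=f\big(\Gamma\sigma u_s\operatorname{diag}(1/\ell,\ell)\big).$$
In $s$, this function has period $1$ and Lipschitz constant $O(\ell^2)$. In $\log|\ell|$, for either sign of $\ell$, it has Lipschitz constant $O(1)$. By (5.2),
$$F(t)=\Phi(\phi(t),\ell(t))+O(|v/\ell(t)|).\tag{5.3}$$

Let $t\in[0,N]$ with $|\ell(t)|\ge1$, and let $0\le h\le N^{2/5}$. On $[t,t+h]$ we have $\phi''\ll\sqrt R/N$, so
$$F(t+h)=\Phi\big(\phi(t)+h\ell(t)^{-2},\ell(t)\big)+O(N^{-1/6}).\tag{5.4}$$
Taking a Fejér mean in $s$ gives
$$F(t+h)=\sum_{|n|\le R^4}\gamma_n(t)\,e\big(nh\ell(t)^{-2}\big)+O(R^{-2}),\qquad|\gamma_n(t)|\le1.\tag{5.5}$$
Here $\gamma_0(t)$ is the mean of $f$ on a closed horocycle, and (5.1) gives $\gamma_0(t)\ll|\ell(t)|^{-c}$.

We first show that sifting by large primes does not disturb correlations of $F$. Let $W$ be $1$ or a weight of level at most $R$. Let $W'$ be a weight of level $z$ for a set of primes exceeding $R^{200}$. Then for $m,m'\in B_j$ with $(j+1)^2\le z$,
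$$\sum_{k\le K_j}(W'(k)-1)W(k)F(mk)\overline{F(m'k)}\ll K_jR^{-1/2}.\tag{5.6}$$

To see this, cut the range into runs of $L$ integers. By (2.1) and (2.2), both $W$ and $WW'$ have sum $O(L)$ on each run. Discard the last run, and those whose first term $k$ has $|\ell(mk)|<1$ or $|\ell(m'k)|<1$. This costs $O(K_jR^{-1/2})$.

On each remaining run insert (5.5) twice, at a cost $O(LR^{-2})$, and expand $W$ by (2.1). There are $O(R^{12})$ exponentials with bounded coefficients. By (2.2), each contributes $O(LR^{-100}+z^8)$. This proves (5.6).

Next we bound the bilinear sums for large primes.

**Lemma 9.** *In Case 2, if $j\ge R^{100}$ and $(j+1)^2\le z$, then*
$$\sum_{k\le K_j}\Big|\sum_{p\in P_j}\nu(p)F(pk)\Big|^2\ll R^{-c}K_j\Big(\frac j{\log j}\Big)^2.\tag{5.7}$$

**Proof.** Write $K=K_j$ and $J=j/\log j$. Consider triples $(p,p',k)$ with $p\ne p'$ in $P_j$, $k\le K$, and $|\ell(pk)|,|\ell(p'k)|\ge R^{1/4}$. The triples excluded by these conditions number $O(R^{-1/4}KJ^2)$.

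Call a triple *resonant* if
$$\operatorname{dist}\Big(\frac{np}{\ell(pk)^2}-\frac{n'p'}{\ell(p'k)^2},\ \mathbb Z\Big)\le N^{-1/4}\tag{5.8}$$
for some integers $(n,n')\ne(0,0)$ with $|n|,|n'|\le R^4$. For a nonresonant triple, (5.5) gives
$$\mathbb E_{0\le h<L}F(p(k+h))\overline{F(p'(k+h))}\ll R^{-c},$$
the average being over integers $h$. Expand the square in (5.7), shift $k$ by $h$, and average. We obtain (5.7) unless there are more than $KJ^2/R$ resonant triples. Assume that there are.

*The slope is almost rational.* The integer $D$ nearest to the expression in (5.8) is $O(R^4z)$. So one choice of $(p,p',n,n',D)$ occurs for $\gg K/z^2$ values of $k$. At these values the polynomial
$$\Pi(k)=np\,\ell(p'k)^2-n'p'\ell(pk)^2-D\,\ell(pk)^2\ell(p'k)^2$$
is $O(R^2N^{-1/4})$. Interpolating at five of them, spaced $\gg K/z^2$ apart, shows that all coefficients of $s\mapsto\Pi(Ks)$ are $O(N^{-0.24})$.

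The integers $np-n'p'$ and $np'-n'p$ are nonzero, because $p,p'$ are distinct primes exceeding $R^4$. If $D=0$, the constant and quadratic coefficients are
$$(np-n'p')w^2\qquad\text{and}\qquad(np'-n'p)v^2K^2pp'.$$
Since $K^2pp'\asymp N^2$, this would give $R\ll N^{-0.24}$. Hence $D\ne0$.

The quartic coefficient now gives $vN\ll N^{-0.06}$, so $w^2\sim R$. The constant coefficient gives $w^{-2}=D/(np-n'p')+O(N^{-0.24})$. Thus there is a reduced fraction $a/q\sim1/R$, with $q\le2R^4z$, such that
$$\ell(t)^{-2}=a/q+O(N^{-0.06})\qquad(0\le t\le N).\tag{5.9}$$

*The denominator is small.* By (5.9), every instance of (5.8) forces $np\equiv n'p'\pmod q$. Suppose $q>R^{20}$. By symmetry take $n\ne0$. Given $n,n',p'$, the prime $p$ then lies in one class modulo $q'=q/(q,n)\ge R^{16}$.

There are $O(R^{-15}J)$ such primes in $P_j$. This follows from Brun–Titchmarsh if $q'\le\sqrt j$, and from counting integers otherwise. So there are $O(R^{-7}KJ^2)$ resonant triples, contrary to assumption. Hence $q\le R^{20}$.

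*The periodic case.* Let $w_0=\pm\sqrt{q/a}$ have the sign of $w$. Put $x_0=\Gamma\sigma\operatorname{diag}(1/w_0,w_0)$ and
$$F_0(t)=f(x_0u_t)=\Phi(at/q,w_0).$$
This function has period $q$. By (5.4) and (5.9), for each $t\in[0,N]$ there is $s\in[0,q]$ such that
$$F(t+h)=F_0(s+h)+O(N^{-0.05})\qquad(0\le h\le qz).$$

Cut the sum (5.7) into runs of $q$ values of $k$, and bound one factor of the square by $O(J)$. It is then enough to prove, for every $b$ on $\mathbb Z/q\mathbb Z$ with $|b|\le1$, that
$$\sum_{p\in P_j}\Psi(p)\ll R^{-c}J,\qquad\text{where }\ \Psi(r)=\max_{0\le s\le q}\big|\mathbb E_{k\bmod q}\,b(k)F_0(s+rk)\big|.$$
Since $q\le j^{1/5}$, Brun–Titchmarsh bounds the left side by $O(J\,\mathbb E_r\Psi(r))$, where $r$ runs over the units modulo $q$.

We estimate this average by multiplying $r$ by small integers; compare the treatment of character twists in [V]. By Lemma 8, every point $x_0u_s$ is $(N,R_0)$-equidistributed with $R_0=R^c$. Let $i=\lfloor R_0^\beta\rfloor$, and let $B$ be the set of $m\in B_i$ prime to $q$. Then
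$$|B|=(2i+1)\varphi(q)/q+O(\tau(q))\gg i/\log R.$$
For a unit $r$, substitute $k\mapsto r^{-1}k$ in $\Psi(rm)$. With suitable $s_m\in[0,q]$ and $|\alpha_m|=1$ we get
$$\sum_{m\in B}\Psi(rm)\le\mathbb E_{k\bmod q}\Big|\sum_{m\in B}\alpha_mF_0(s_m+mk)\Big|\ll i^{1-c},$$
by Corollary 7 and periodicity. Averaging over $r$ gives $\mathbb E_r\Psi(r)\ll i^{-c}\log R\ll R^{-c}$. ∎

We can now finish Case 2. By Lemma 8, $x$ is $(N,R_1)$-equidistributed with $R_1=R^c$. Apply Lemma 2 with
$$\mathcal J=\{j:2\le j\le R_1^\beta\}\ \cup\ \{j:j\ge R^{100},\ (j+1)^2\le z\}.$$
By Mertens' theorem,
$$V\ll\frac1{\log R}\cdot\frac{\log R}{\log N}=\frac1{\log N}.$$

For $j$ in the first range we have $1_{Q_j}\ll V_jWW'$, where $W$ and $W'$ are the weights for the small and the large primes of $\mathcal P_{>j}$, of levels $R_1^{3\beta}$ and $z$. Remove $W'$ by (5.6) and apply Corollary 7. This gives $\varepsilon_j\ll j^{-c}$, so the first range contributes $O(NV)$ to (2.5).

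For $j$ in the second range we have $1_{Q_j}\ll V_jW'$. Now (5.6) and Lemma 9 give $\varepsilon_j\ll R^{-c}$. Here $V_j\ll\log j/\log N$, so the second range contributes $O(NR^{-c})$. This proves Theorem 2. ∎

**Proof of Theorem 1.** By the prime number theorem with its classical error term, we may assume $\int f=0$. Let $\mathcal L=\log N$, and let $A=1/c$ with $c$ as in Theorem 2. If $R=R(x,N)\ge\mathcal L^A$, we are done.

Otherwise we use the following case of a theorem of Matomäki and Shao [M-S, Theorem 1.4]. For every $A'$, uniformly over real polynomials $\pi$ of degree at most $3$,
$$\sum_{t<n\le t+t^{0.7}}\mu(n)e(\pi(n))\ll_{A'}t^{0.7}(\log t)^{-A'}.\tag{5.10}$$

Apart from $O(N/\mathcal L)$ integers, $[1,N]$ is a disjoint union of intervals $(t,t+t^{0.7}]$ with $t\ge N/\mathcal L$ and $|\ell(t)|\ge\sqrt R/\mathcal L$. On such an interval,
$$v/\ell\ll\mathcal L/N,\qquad\ell^2\phi^{(4)}\ll(\mathcal L/N)^3.$$
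So (5.3) and Taylor's theorem give $F(n)=\Phi(\pi(n),\ell(t))+O(N^{-0.1})$, with $\pi$ of degree at most $3$.

The function $\Phi(\cdot,\ell(t))$ has Lipschitz constant $O(\mathcal L^A)$. It is therefore within $O(1/\mathcal L)$ of its Fejér mean of order $\lceil\mathcal L^{A+2}\rceil$. Apply (5.10) to each term of that mean, with $A'=A+3$, and sum over the intervals. This gives (1.1). ∎

## Section 6. Some further comments

The Möbius function enters only in the proof of Theorem 1, through the prime number theorem and (5.10). The latter depends on Siegel's theorem, so our constant in (1.1) is ineffective. Theorems 2 and 3 use only Mertens' estimates and upper bound sieves.

For $\mu$ itself one expects a saving of every power of $\log N$, and one expects dense horocycle orbits to equidistribute at prime times. We have proved neither. Our bilinear estimates require one variable to be at most a small power of $N$. The integers with no prime factor in that range number about $N/\log N$, and we bound their contribution trivially. Note 2 shows that no argument valid for all bounded multiplicative functions can do better.
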